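# The complexity of polynomial progressions: a sharp bound, an exact formula, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest Host–Kra factor and the smallest Gowers norm that control an arbitrary polynomial progression $x,x+P_1(y),\dots,x+P_t(y)$. Both are given by one explicit algebraic invariant. We prove that this invariant is at most $t-1$, whatever the degrees of the polynomials. Thus $\mathcal Z_{t-1}$ is characteristic for any $t\ge2$ essentially distinct polynomials, as had been conjectured. We also disprove the conjectures that Host–Kra complexity equals Weyl complexity and that true complexity equals algebraic complexity. They hold up to algebraic complexity 2 and fail at 3.

## 1. Introduction

### The problem

A *pattern* is a tuple $\Psi=(\psi_0,\dots,\psi_t)$, $t\ge1$, of nonconstant integer-valued polynomials on $\mathbb Z^D$ with $\psi_j(0)=0$. A *progression* is a pattern $\psi_j(x,y)=x+P_j(y)$, where $y\in\mathbb Z^{D-1}$ and $P_0=0,P_1,\dots,P_t$ are distinct. Following Kuca [K23], there are four notions of complexity at an index $i$.

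**True complexity.** For a large prime $N$, put
$$\Lambda_N(f_0,\dots,f_t)=\mathbb E_{\mathbf n\in(\mathbb Z/N\mathbb Z)^D}\prod_j f_j(\psi_j(\mathbf n)).$$
Then $\mathcal T_i$ is the least $s\ge0$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that, for all large primes $N$ and all 1-bounded $f_j$, the bound $\|f_i\|_{U^{s+1}}\le\delta$ implies $|\Lambda_N|\le\varepsilon$.

**Host–Kra and Weyl complexity.** For a progression and an invertible probability-preserving system $(X,\mu,T)$, put
$$\mathcal L(f_0,\dots,f_t)=\lim_{Y\to\infty}\mathbb E_{y\in[Y]^{D-1}}\int\prod_jT^{P_j(y)}f_j\,d\mu .$$
Let $\mathcal Z_s$ be the Host–Kra factor of order $s$. Then $\mathcal{HK}_i$ is the least $s$ such that $\mathbb E(f_i|\mathcal Z_s)=0$ implies $\mathcal L=0$, for all bounded functions on all totally ergodic systems. The Weyl complexity $\mathcal W_i$ is defined in the same way using only Weyl systems, that is, ergodic unipotent affine maps of tori.

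**Algebraic complexity.** $\mathcal A_i$ is the largest degree of $Q_i$ in a polynomial identity $\sum_jQ_j(\psi_j(\mathbf n))=0$.

The main conjecture about these quantities [K23, Conjecture 1.9] is that every progression with $y\in\mathbb Z$ satisfies
$$\mathcal{HK}_i=\mathcal W_i=\mathcal T_i=\mathcal A_i\le t-1. \tag{1}$$
The ergodic parts originate in work of Bergelson, Leibman and Lesigne [BLL], Leibman [L10] and Frantzikinakis [F08, F16]. The equality of Host–Kra and Weyl complexity is Problem 33 in the recent survey [K26]. The equality $\mathcal T_i=\mathcal A_i$ is the polynomial analogue of the Gowers–Wolf conjecture [GW]; see [P23, §4.3].

### Previous results

- Host and Kra [HK05b] and Leibman [L05a] proved that $\mathcal{HK}_i$ is finite. For $y\in\mathbb Z$, Peluse [P19, Proposition 2.2] proved that $\mathcal T_i$ is finite. The resulting bounds depend on the degrees.
- Linearly independent $P_1,\dots,P_t$ were treated in [FK] and [P19]. Frantzikinakis [F08] found the optimal factors for $t\le3$.
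- Kuca [K23] proved $\mathcal W_i=\mathcal A_i\le\min(\mathcal{HK}_i,\mathcal T_i)$. He also proved (1) for *homogeneous* progressions, whose identities are spanned by those of the form $\sum_ja_j\psi_j^k=0$.
- For linear forms, the Gowers–Wolf conjecture was proved by Green and Tao [GT10] in the flag case and by Altman [A22a, A22b] in general.

The bound $t-1$ was open even for Weyl systems [F16].

### New results

The right invariant uses identities in several independent copies of the pattern.

**Definition.** An *$r$-relation* is a tuple $Q_0,\dots,Q_t\in\mathbb R[u_1,\dots,u_r]$ such that
$$\sum_{j=0}^tQ_j\big(\psi_j(\mathbf n_1),\dots,\psi_j(\mathbf n_r)\big)=0 \tag{2}$$
identically in $\mathbf n_1,\dots,\mathbf n_r$. The *stable complexity* $\mathcal S_i$ is the supremum of the total degree of $Q_i$, over all $r\ge 1$ and all $r$-relations.

Taking $r=1$ shows $\mathcal A_i\le\mathcal S_i$.

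**Theorem A (sharp bound).** Every progression satisfies $\mathcal S_i\le t-1$. Moreover:

1. Let $t\ge2$, let $(X,\mu,T)$ be ergodic, and let $f_1,\dots,f_t\in L^\infty(\mu)$. If $\mathbb E(f_i|\mathcal Z_{t-1})=0$ for some $i$, then
$$\mathbb E_{y\in[Y]^{D-1}}\,T^{P_1(y)}f_1\cdots T^{P_t(y)}f_t\longrightarrow0\quad\text{in }L^2(\mu).$$
2. If $y$ is a single variable, then $\mathcal T_i\le t-1$ for all $i$. That is, the $U^t$ norm controls the progression.

Arithmetic progressions show that the bound is sharp.

**Theorem B (exact formula).** Every progression satisfies $\mathcal{HK}_i=\mathcal S_i$. Every pattern with $\mathcal T_0,\dots,\mathcal T_t$ finite satisfies $\mathcal T_i=\mathcal S_i$. In particular, $\mathcal{HK}_i=\mathcal T_i=\mathcal S_i$ for every progression with $y\in\mathbb Z$.

**Theorem C (counterexample).** If a progression has $\mathcal A_i\le2$, then $\mathcal S_i=\mathcal A_i$. However, the progression
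$$x,\quad x+y,\quad x+2y,\quad x+3y,\quad x+4y,\quad x+y^3-y^2,\quad x+y^3,\quad x+y^3+y^2-y \tag{3}$$
has $\max_i\mathcal W_i=\max_i\mathcal A_i=3$, while $\mathcal{HK}_i=\mathcal T_i\ge4$ for $0\le i\le4$.

Together with Kuca's equality, these theorems decide every assertion in (1). The correct statement is
$$\mathcal W_i=\mathcal A_i\le\mathcal S_i=\mathcal{HK}_i=\mathcal T_i\le t-1,$$
and the first inequality can be strict.

For a progression, $\mathcal S_i$ is computable by finite linear algebra. The degrees are at most $t-1$, and variables absent from a chosen top monomial of $Q_i$ can be set to zero, so $r\le t$ suffices. For linear forms, substituting $\mathbf n_l=\lambda_l\mathbf n$ with generic $\lambda_l$ gives $\mathcal S_i=\mathcal A_i$. Thus Theorem B contains the Gowers–Wolf theorem in $\mathbb Z/N\mathbb Z$, without a flag condition. Our results in $\mathbb Z/N\mathbb Z$ are qualitative: they give no rate for $\delta$ in terms of $\varepsilon$.

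Sections 2 and 3 are elementary algebra. Section 5 builds on Altman's idea [A22b] of factorising and counting in the Lie algebra using a linear notion of irrationality. The link between the two parts is that a linear functional annihilating the Lie algebra of an orbit turns each $r$-fold bracket into an $r$-relation.

## 2. The degree bound

We first prove a vanishing estimate. Only the case $\rho=0$ is needed later, but the induction requires general $\rho$.

**Lemma 1.** Let $P_1,\dots,P_n\in\mathbb R[y]$ be distinct polynomials of degree at most $d$ with $P_j(0)=0$. Let $c_1,\dots,c_n\in\mathbb R[[z]]$ be nonzero, and put
$$m=\min_j\operatorname{ord}_zc_j,\qquad F=\sum_{j=1}^nc_j(z)e^{zP_j(y)}.$$
Let $\rho\ge0$ satisfy $\rho d<1$. Then $F\ne0$, and every monomial $z^ay^b$ of $F$ that minimises $a-\rho b$ satisfies $a\le m+n-1$.

*Proof.* Every monomial of $F$ has $a\ge m$ and $b\le d(a-m)$. Hence
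$$a-\rho b\ge m+(1-\rho d)(a-m).$$
So if $F\neq0$, the minimum is at least $m$ and is attained by finitely many monomials.

We induct on $d$. If $d=0$, then $n=1$ and $F=c_1$, and the claim is clear.

Let $d\ge1$. Group the $P_j$ by their coefficient $\lambda$ of $y^d$, and write
$$F=\sum_\lambda e^{\lambda zy^d}F_\lambda.$$
Each $F_\lambda$ is a sum of the same kind with polynomials of degree at most $d-1$. Call its parameters $n_\lambda$ and $m_\lambda$.

Apply the induction hypothesis to $F_\lambda$ with $1/d$ in place of $\rho$. Let $w_\lambda$ be the minimum of $a-b/d$ over the monomials of $F_\lambda$. Put $Y=z^{1/d}y$. The terms attaining the minimum sum to $z^{w_\lambda}\pi_\lambda(Y)$, where $\pi_\lambda$ is a nonzero polynomial, of degree $\delta_\lambda$ say. We obtain
$$w_\lambda\ge m_\lambda,\qquad w_\lambda+\frac{\delta_\lambda}d\le m_\lambda+n_\lambda-1,\qquad\text{and hence}\qquad\frac{\delta_\lambda}d+1\le n_\lambda. \tag{4}$$

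Let $w=\min_\lambda w_\lambda$. All monomials of $F$ satisfy $a-b/d\ge w$. The terms with equality sum to $z^w\Phi(Y)$, where
$$\Phi(Y)=\sum_{\lambda:\,w_\lambda=w}\pi_\lambda(Y)e^{\lambda Y^d}.$$

We claim that $\Phi$ has a nonzero term $Y^{b_0}$ with
$$\frac{b_0}d\le\sum_\lambda\Big(\frac{\delta_\lambda}d+1\Big)-1. \tag{5}$$
Choose $\kappa\in\{0,\dots,d-1\}$ such that some $\pi_\lambda$ occurring in $\Phi$ has an exponent congruent to $\kappa$ modulo $d$. The terms of $\Phi$ with exponents in that class sum to $Y^\kappa\Theta(Y^d)$, where
$$\Theta(X)=\sum_{\lambda\in L}\theta_\lambda(X)e^{\lambda X}.$$
Here $L$ is nonempty, and the $\theta_\lambda$ are nonzero polynomials with $\kappa+d\deg\theta_\lambda\le\delta_\lambda$. The function $\Theta$ is a nonzero solution of a constant-coefficient linear differential equation of order $M=\sum_{\lambda\in L}(\deg\theta_\lambda+1)$. It therefore vanishes at $0$ to order at most $M-1$. We can thus take $b_0\le\kappa+d(M-1)$, which gives (5).

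So $F$ contains the monomial $z^{a_0}y^{b_0}$ with $a_0=w+b_0/d$. In particular $F\ne0$. Choose $\lambda_0$ with $m_{\lambda_0}=m$. By (4) and (5),
$$a_0\le\Big(w_{\lambda_0}+\frac{\delta_{\lambda_0}}d\Big)+\sum_{\lambda\ne\lambda_0}\Big(\frac{\delta_\lambda}d+1\Big)\le m+n-1.$$
Finally, a monomial $z^ay^b$ of $F$ with $a>a_0$ satisfies
$$a-\rho b=(1-\rho d)a+\rho d\Big(a-\frac bd\Big)>(1-\rho d)a_0+\rho d\,w=a_0-\rho b_0.$$
It is therefore not a minimiser. ∎

**Proposition 2.** Every progression satisfies $\mathcal S_i\le t-1$.

*Proof.* Restrict $y$ to a line through the origin on which the $P_j$ remain distinct. This preserves relations, so we may assume that $y$ is one variable.

Let $R=\mathbb R[[z]]$. For nonempty $J\subseteq\{0,\dots,t\}$, write
$$(e^{zP_j(y)})_{j\in J}=\sum_{b\ge0}y^bv_b,\qquad v_b\in R^J.$$
Let $E_J$ be the $R$-module generated by the $v_b$. It is the projection of $E:=E_{\{0,\dots,t\}}$ to the coordinates in $J$. We claim that
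$$z^{|J|-1}R^J\subseteq E_J. \tag{6}$$
By the Smith normal form, $R^J$ has a basis such that $E_J$ is spanned by multiples of the basis vectors. If (6) fails, some member $c=(c_j)$ of the dual basis maps $E_J$ into $z^{|J|}R$. Some $c_j$ is a unit, yet $\sum_jc_je^{zP_j(y)}$ is divisible by $z^{|J|}$. After discarding zero coefficients, this contradicts Lemma 1 with $\rho=m=0$.

Now let $(Q_j)$ be an $r$-relation. By Taylor's formula, (2) says that
$$\sum_je^{P_j(y_1)\partial_1}\cdots e^{P_j(y_r)\partial_r}Q_j=0 .$$
Extract coefficients in $y_1,\dots,y_r$, and then apply power series in the $\partial_l$, which act on polynomials as finite sums. This gives
$$\sum_jv^{(1)}_j(\partial_1)\cdots v^{(r)}_j(\partial_r)Q_j=0\qquad\text{for all }v^{(1)},\dots,v^{(r)}\in E. \tag{7}$$

Let $k_1+\dots+k_r=t$ with $k_l\ge0$. Partition $\{0,\dots,t\}\setminus\{i\}$ into sets $J_l$ of sizes $k_l$. By (6) for $J_l\cup\{i\}$, there is $v^{(l)}\in E$ that equals $z^{k_l}$ at $i$ and vanishes on $J_l$. With these choices, (7) reads $\partial_1^{k_1}\cdots\partial_r^{k_r}Q_i=0$. All derivatives of $Q_i$ of order $t$ therefore vanish. ∎

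## 3. Stable versus algebraic complexity

For a progression, relations are preserved by each $\partial_l$, as one sees by differentiating (2) in $x_l$.

**Proposition 3.** If a progression has $\mathcal A_i\le2$, then $\mathcal S_i=\mathcal A_i$.

*Proof.* Put $w=\mathcal A_i$ and suppose that $\mathcal S_i>w$. By differentiating, we find an $r$-relation with $\deg Q_i=w+1\le3$. Let $H$ be the top homogeneous part of $Q_i$.

Take $\epsilon\in\{0,1\}^r$ and an index $l$ with $\epsilon_l=1$. Take the differential of (2) in $\mathbf n_l$, and then set $\mathbf n_k=\epsilon_k\mathbf n$ for all $k$. We get
$$\sum_j(\partial_lQ_j)(\psi_j(\mathbf n)\epsilon)\,d\psi_j(\mathbf n)=0.$$
So the polynomials $\int_0^u(\partial_lQ_j)(v\epsilon)\,dv$ form a 1-relation. Its $i$th entry has degree at most $w$, which forces $\partial_lH(\epsilon)=0$.

Vectors $\epsilon$ with one nonzero entry show that $H$ contains no pure powers. Vectors with two nonzero entries then exclude terms $u_ku_l$. They also exclude $au_k^2u_l+bu_ku_l^2$, because they give $2a+b=a+2b=0$. Vectors with three nonzero entries finally exclude $u_ku_lu_m$. Hence $H=0$, a contradiction. ∎

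**Proposition 4.** The progression (3) has $\max_i\mathcal A_i=3$, and $\mathcal S_i\ge4$ for $0\le i\le4$.

*Proof.* Here $P_5=y^3-y^2$, $P_6=y^3$ and $P_7=y^3+y^2-y$. Put $b=(b_5,b_6,b_7)=(1,-2,1)$. Direct expansion gives
$$\sum_{j=5}^7b_j\big(x+P_j(y)\big)\big(x'+P_j(y')\big)=-xy'-x'y+yy'-yy'(y+y')-yy'(y-y')^2. \tag{8}$$

*A 2-relation of degree 4.* Put
$$H_2=uv,\qquad H_3=uv(u+v),\qquad H_4=uv(u-v)^2,$$
and let $\Delta H(x,x')=H(x+y,x'+y')-H(x,x')$. Since $\Delta^kH_k=k!\,H_k(y,y')$, the right side of (8) equals
$$-\Delta H_2+\Delta^2H_2-\tfrac16\Delta^3H_3-\tfrac1{24}\Delta^4H_4 .$$
This is a sum of polynomials evaluated at $(x+jy,x'+jy')$ for $0\le j\le4$. So (8) gives a 2-relation whose $j$th entry, for $j\le4$, has top part $\frac{(-1)^j}{24}\binom4jH_4$.

*No 1-relation has degree 4 or more.* Suppose one does. By differentiating, we may assume $\max_j\deg Q_j=4$. Then
$$S(x,y)=\sum_{j=5}^7Q_j(x+P_j(y))=-\sum_{j=0}^4Q_j(x+jy)$$
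has total degree at most 4. We use two computations, with sums over $5\le j\le7$.

(a) If $\sum a_jP_j^2$ has degree at most 4, then $a$ is a multiple of $b$. Indeed, the coefficients of $y^6$ and $y^5$ are $a_5+a_6+a_7$ and $2(a_7-a_5)$.

(b) $\sum b_jP_j^3=3y^7-6y^6+3y^4-y^3$.

Suppose that one of $Q_5,Q_6,Q_7$ has degree at least 3. Differentiating $S$ in $x$ if necessary, we obtain polynomials $R_j=a_ju^3+\cdots$ of degree at most 3, with $a\ne0$, such that $\sum R_j(x+P_j(y))$ has total degree at most 4. The coefficient of $x^1$ in this sum is $3\sum a_jP_j^2$ plus terms of degree at most 3. By (a), $a$ is a multiple of $b$. The coefficient of $x^0$ is $\sum a_jP_j^3$ plus terms of degree at most 6. By (b) it has degree 7, a contradiction.

So $Q_5,Q_6,Q_7$ have degree at most 2. Applying (a) to $S(0,y)$ shows that their coefficients of $u^2$ form a multiple of $b$. By (8),
$$\sum b_j(x+P_j(y))^2=-2xy+y^2-2y^3.$$
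Hence $S$ has total degree at most 3. The forms $(x+jy)^4$, $0\le j\le4$, are linearly independent, so $Q_0,\dots,Q_4$ also have degree at most 3. This contradicts $\max_j\deg Q_j=4$.

Finally, the fourth difference of $u^3$ is a 1-relation of degree 3. ∎

## 4. Background on nilsequences

In a nilmanifold $G/\Gamma$, the group $G$ is connected and simply connected. Its Lie algebra $\mathfrak g$ has the rational structure $\mathfrak g_{\mathbb Q}=\operatorname{span}_{\mathbb Q}\log\Gamma$. We write $v*w=\log(e^ve^w)$; this is given by the Baker–Campbell–Hausdorff (BCH) formula. We use standard facts on rational subgroups and lattices from [CG, Chapter 5].

A *nilsequence* is a sequence $\phi(n)=F(e^{p(n)}\Gamma)$, with $p$ a $\mathfrak g$-valued polynomial and $F$ Lipschitz. It has *degree at most $s$* if there is a rational filtration
$$\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\dots\supseteq\mathfrak g_{s+1}=0,\qquad[\mathfrak g_a,\mathfrak g_b]\subseteq\mathfrak g_{a+b},$$
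such that the coefficient of $n^k$ in $p$ lies in $\mathfrak g_k$.

A *family* is a sequence $(\phi_N)$ of nilsequences on one nilmanifold, with $\deg p_N$, $\|F_N\|_\infty$ and the Lipschitz constants of $F_N$ bounded independently of $N$. It has degree at most $s$ if one such filtration serves for all $N$.

We fix a nonprincipal ultrafilter $\mathcal U$ on the set of indices $N$. "For most $N$" means for a set of $N$ belonging to $\mathcal U$. We write $e(v)=e^{2\pi iv}$.

We quote five results.

**(F1) Means exist** [L05b]. For a polynomial $p:\mathbb Z^D\to\mathfrak g$ and continuous $F$, the averages of $F(e^{p(\mathbf n)}\Gamma)$ converge to the same limit along every Følner sequence. We denote this mean by $\mathbb M_{\mathbf n}$.

**(F2) Equidistribution** [GT12, with its erratum]. Fix $G/\Gamma$, $D$, $d$, a continuous $F$ and $\varepsilon>0$. There is a finite set of nonzero rational Lie homomorphisms $\eta:\mathfrak g\to\mathbb R$ with the following property. If $\deg p\le d$ and
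$$\Big|\mathbb M_{\mathbf n}F(e^{p(\mathbf n)}\Gamma)-\int F\Big|>\varepsilon,$$
then some $\eta$ in the set satisfies $\eta(p(\mathbf n))-\eta(p(0))\in\mathbb Z$ for all $\mathbf n$.

This is the limiting form of the Green–Tao theorem. To deduce it, approximate $F$ by a Lipschitz function, and use the filtration that repeats each term of the lower central series $d$ times. For each large $L$, that theorem gives a nontrivial horizontal character $\eta$ of bounded size such that the nonconstant Taylor coefficients of $\eta\circ p$, in the binomial basis, are within $O(1/L)$ of integers. One $\eta$ occurs for infinitely many $L$.

**(F3) Direct theorem** [GTZ11, Proposition 1.4 and Appendix G]. Given a family $(\chi_N)$ of degree at most $s$ and $\delta>0$, there is $c>0$ such that, for all $N$, $L$ and 1-bounded $f$,
$$|\mathbb E_{n\in[L]}f(n)\overline{\chi_N(n)}|\ge\delta\quad\Longrightarrow\quad\|f\|_{U^{s+1}[L]}\ge c.$$

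**(F4) Periodic inverse theorem** ([GTZ12] and [M, Theorem 1.4]; see also [CS]). Given $k\ge1$ and $\delta>0$, there is $c>0$ such that every 1-bounded $f$ on $\mathbb Z/N\mathbb Z$ with $\|f\|_{U^{k+1}}\ge\delta$ has correlation at least $c$ with a 1-bounded $N$-periodic nilsequence. The nilmanifold belongs to a finite list depending only on $k,\delta$. The degree of the polynomial and the Lipschitz constant are bounded in terms of $k,\delta$.

**(F5) Ergodic structure theory** [HK05a, HK05b, L05a, HK18]. Let the system be ergodic.

- The averages in Theorem A(1) converge in $L^2$. For all large $k$, the value of $\mathcal L$ is unchanged when each $f_j$ is replaced by $\mathbb E(f_j|\mathcal Z_k)$.
- $\mathcal Z_k$ is an inverse limit of ergodic nilsystems, possibly disconnected. Also, $\mathbb E(f|\mathcal Z_s)=0$ if and only if the Host–Kra seminorm $\|f\|_{U^{s+1}(X)}$ vanishes.
- An ergodic nilsystem is uniquely ergodic. If $f$ is smooth on it, then $\mathbb E(f|\mathcal Z_s)$ is smooth and $f(T^nx_0)$ is a nilsequence.

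For a nilsequence $\phi$, with $\mathcal C$ denoting complex conjugation, put
$$\|\phi\|_{U^k}^{2^k}=\mathbb M_{x,\mathbf h}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\phi(x+\omega\cdot\mathbf h).$$
By (F1), $\|\phi\|_{U^k}=\lim_L\|\phi\|_{U^k[L]}$. If $\phi$ is $N$-periodic, this is its Gowers norm on $\mathbb Z/N\mathbb Z$.

Suppose that the $f_j$ are continuous functions on a uniquely ergodic system, and that the sequences $\phi_j(n)=f_j(T^nx_0)$ are nilsequences. Then
$$\mathcal L(f_0,\dots,f_t)=\mathbb M_{\mathbf n}\prod_j\phi_j(\psi_j(\mathbf n)),\qquad\|f_j\|_{U^k(X)}=\|\phi_j\|_{U^k}. \tag{9}$$
Indeed, unique ergodicity expresses the left sides through iterated Cesàro limits along the orbit. An iterated limit is a limit along a suitable Følner sequence of boxes, so (F1) applies.

## 5. Counting patterns in nilsequences

Call real sequences $(\alpha_{l,N})_N$, $1\le l\le m$, *generic* if for every nonzero $k\in\mathbb Q^m$ we have $\sum_lk_l\alpha_{l,N}\notin\mathbb Z$ for most $N$.

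**Lemma 5.** Let $p_1,\dots,p_m:\mathbb Z^D\to\mathfrak g$ be polynomials with coefficients in $\mathfrak g_{\mathbb Q}$ and $p_l(0)=0$. Let $\mathfrak h$ be the Lie algebra generated by their values, and let $\nu$ be the Haar measure on $\exp(\mathfrak h)\Gamma/\Gamma$. If the $\alpha_{l,N}$ are generic, then for all $q\ge1$, $\mathbf a\in\mathbb Z^D$ and continuous $F$,
$$\lim_{\mathcal U}\mathbb M_{\mathbf n}F\Big(\exp\Big(\sum_l\alpha_{l,N}\,p_l(\mathbf a+q\mathbf n)\Big)\Gamma\Big)=\int F\,d\nu .$$

*Proof.* The algebra $\mathfrak h$ is rational. If the conclusion fails, (F2) gives a single nonzero rational homomorphism $\eta:\mathfrak h\to\mathbb R$ such that, for most $N$,
$$\sum_l\alpha_{l,N}\big(\eta(p_l(\mathbf a+q\mathbf n))-\eta(p_l(\mathbf a))\big)\in\mathbb Z\qquad\text{for all }\mathbf n.$$
By genericity, each polynomial $\eta\circ p_l$ is constant on $\mathbf a+q\mathbb Z^D$. It is therefore constant, and equal to $\eta(p_l(0))=0$. So $\eta$ vanishes on the generators of $\mathfrak h$, a contradiction. ∎

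**Lemma 6.** Let $p_l(u)=\sum_{k\ge1}a_{l,k}u^k$, $1\le l\le m$, be polynomials whose coefficients lie in $\mathfrak g_{\mathbb Q}$ and generate $\mathfrak g$. Let $\mathfrak g_k$ be the span of all brackets
$$[\dots[a_{l_1,k_1},a_{l_2,k_2}],\dots,a_{l_r,k_r}],\qquad r\ge1,\quad k_1+\dots+k_r\ge k.$$
For a pattern $\Psi$, let $\mathfrak h_\Psi\subseteq\mathfrak g^{t+1}$ be the Lie algebra generated by all the vectors $(p_l(\psi_j(\mathbf n)))_{j=0}^t$.

Then $(\mathfrak g_k)$ is a rational filtration, and $\mathfrak h_\Psi$ projects onto each coordinate. If $s\ge\mathcal S_i$, then $\mathfrak h_\Psi$ contains the copy of $\mathfrak g_{s+1}$ in the $i$th coordinate.

*Proof.* The first assertion follows from the Jacobi identity. The second holds because $\psi_j$ takes infinitely many values, so the values of $p_l\circ\psi_j$ span the same space as the coefficients of $p_l$.

For the third, let $(\ell_0,\dots,\ell_t)\in(\mathfrak g^*)^{t+1}$ annihilate $\mathfrak h_\Psi$. Fix $l_1,\dots,l_r$ and put
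$$Q_j(u_1,\dots,u_r)=\ell_j\big([\dots[p_{l_1}(u_1),p_{l_2}(u_2)],\dots,p_{l_r}(u_r)]\big).$$
Brackets in $\mathfrak g^{t+1}$ are taken coordinatewise, so $(Q_j)$ is an $r$-relation. Hence $\deg Q_i\le s$. The coefficient of $u_1^{k_1}\cdots u_r^{k_r}$ in $Q_i$ is the value of $\ell_i$ on the bracket displayed in the statement. So $\ell_i$ vanishes on $\mathfrak g_{s+1}$, and the assertion follows by duality. ∎

**Proposition 7.** Let $\Psi$ be a pattern, let $s\ge\mathcal S_i$ be an integer, and let $\phi_0,\dots,\phi_t$ be 1-bounded families. There is $q\ge1$ such that, for each $\mathbf a\in\mathbb Z^D$, some 1-bounded family $\chi$ of degree at most $s$ satisfies
$$\Big|\lim_{\mathcal U}\mathbb M_{\mathbf n}\prod_j\phi_{j,N}\big(\psi_j(\mathbf a+q\mathbf n)\big)\Big|^2\le\Big|\lim_{\mathcal U}\mathbb M_n\,\phi_{i,N}\big(\psi_i(\mathbf a)+qn\big)\overline{\chi_N(n)}\Big| . \tag{10}$$

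*Proof.* **Step 1: normalisation.** Passing to a product nilmanifold, write $\phi_{j,N}(n)=F_{j,N}(g_N(n)\Gamma)$. By composing with the nearest-point projection to the unit disc, we may assume $|F_{j,N}|\le1$.

Write $g_N(0)=c_N\lambda_N$, with $c_N$ in a fixed compact set and $\lambda_N\in\Gamma$. Replace $g_N$ by $c_N^{-1}g_N\lambda_N^{-1}$, and $F_{j,N}$ by $F_{j,N}(c_N\,\cdot)$. Now $g_N=e^{p_N}$, where $p_N(0)=0$ and $\deg p_N$ is bounded. By Arzelà–Ascoli, $F_{j,N}$ converges uniformly along $\mathcal U$ to a Lipschitz function $F_j$. Replacing $F_{j,N}$ by $F_j$ changes neither side of (10).

**Step 2: factorisation.** This step is an ultrapower version of the qualitative factorisation in [A22b, §2].

Let $K$ be the field of real sequences modulo agreement for most $N$. Let $A\subset K$ be the $\mathbb Q$-subalgebra of sequences $(b_N/k)$ with $b_N\in\mathbb Z$ and $k$ independent of $N$. Choose a $\mathbb Q$-subspace $B$ with $K=A\oplus B$. Regard $p=(p_N)$ as a polynomial with coefficients in $\mathfrak g_{\mathbb Q}\otimes K$.

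We claim that $p=p'*v$, where $p'(0)=v(0)=0$, the coefficients of $p'$ lie in $\mathfrak g_{\mathbb Q}\otimes B$, and those of $v$ lie in $\mathfrak g_{\mathbb Q}\otimes A$.

Suppose that $p*(-v)=p'+w$, where $p'$ and $v$ are of this kind and $w$ takes values in the $k$th term of the lower central series. For $k=1$ this holds with $p'=v=0$. Split $w=w_A+w_B$ according to $K=A\oplus B$. Both parts lie in the $k$th term, since that term is rational. By BCH,
$$p*(-v)*(-w_A)\equiv p'+w_B$$
modulo the $(k+1)$st term. Replace $v$ by $w_A*v$, and $p'$ by $p'+w_B$. The new $v$ has coefficients in $\mathfrak g_{\mathbb Q}\otimes A$ because $A$ is a $\mathbb Q$-algebra. By nilpotency the process terminates, which proves the claim.

Choose a $\mathbb Q$-basis for the span of the coordinates of the coefficients of $p'$. This gives
$$p'_N=\sum_{l=1}^m\alpha_{l,N}\,p_l,$$
where the $p_l$ are rational polynomials, independent of $N$, with $p_l(0)=0$. The $\alpha_{l,N}$ are generic because $A\cap B=0$.

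**Step 3: the rational part.** The coefficients of $v_N$ lie in a fixed additive lattice $\Omega\subset\mathfrak g_{\mathbb Q}$. By BCH, there is an additive lattice $\Omega'\subset\mathfrak g_{\mathbb Q}$ such that
$$(-w)*(w+q_1w')\in q_1\Omega'\qquad\text{for all }w,w'\in\Omega\text{ and all integers }q_1\ge1.$$
Choose $q_1$ with $q_1\Omega'\subseteq\log\Gamma$. For $w\in\Omega$, the point $e^w\Gamma$ then depends only on $w$ modulo $q_1\Omega$. There are finitely many possibilities for the coefficients of $v_N$ modulo $q_1\Omega$. So there is a single $q_1$-periodic sequence $\gamma_n\in\exp\mathfrak g_{\mathbb Q}$ such that, for most $N$,
$$g_N(n)\Gamma=e^{p'_N(n)}\gamma_n\Gamma\qquad\text{for all }n.$$
Choose a multiple $q$ of $q_1$ such that $\psi_j(\mathbf a+q\mathbf n)\equiv\psi_j(\mathbf a)\pmod{q_1}$ for all $j,\mathbf a,\mathbf n$.

**Step 4: counting.** Let $\mathfrak g'$ be the Lie algebra generated by the coefficients of the $p_l$, with the filtration of Lemma 6. Put
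$$G'=\exp\mathfrak g',\qquad\Gamma'=G'\cap\bigcap_n\gamma_n\Gamma\gamma_n^{-1}.$$
Rational conjugates of $\Gamma$ are commensurable with $\Gamma$. So $\Gamma'$ is a lattice in $G'$, compatible with the given rational structure. Define $F'_j(g\Gamma')=F_j(g\gamma_{\psi_j(\mathbf a)}\Gamma)$.

By Lemma 5, the left side of (10) is $|\int\bigotimes_jF'_j\,d\nu|^2$, where $\nu$ is the Haar measure associated with $\mathfrak h_\Psi$. By Lemma 6, the $i$th marginal of $\nu$ is the Haar measure of $G'/\Gamma'$, and $\nu$ is invariant under $G'_{s+1}=\exp\mathfrak g'_{s+1}$ acting on the $i$th coordinate alone. Hence the $i$th marginal of $(\bigotimes_{j\ne i}F_j')\,\nu$ has a $G'_{s+1}$-invariant density $h$ with $|h|\le1$.

Let $\widetilde F$ be the average of $F'_i$ over the compact $G'_{s+1}$-orbits. It is a 1-bounded Lipschitz function on $G'/G'_{s+1}\Gamma'$, and
$$\Big|\int\bigotimes_jF'_j\,d\nu\Big|^2=\Big|\int\widetilde Fh\Big|^2\le\int|\widetilde F|^2=\int F_i'\,\overline{\widetilde F}.$$
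Put $\chi_N(n)=\widetilde F\big(e^{p'_N(\psi_i(\mathbf a)+qn)}\Gamma'\big)$. This is a family of degree at most $s$ on the quotient $G'/G'_{s+1}\Gamma'$. By Lemma 5 with $D=1$, the last integral equals the right side of (10). ∎

## 6. Upper bounds

**Proposition 8.** Let $\Psi$ be a progression and let $s\ge\mathcal S_i$. Let $(X,\mu,T)$ be ergodic, and totally ergodic if $s=0$. If $\mathbb E(f_i|\mathcal Z_s)=0$, then $\mathcal L(f_0,\dots,f_t)=0$.

*Proof.* On uniformly bounded functions, $\mathcal L$ is $L^2$-continuous. The projection of $f_i$ to any factor is orthogonal to the $\mathcal Z_s$ of that factor. So by (F5) we may assume that $X$ is a nilsystem. Approximate each $f_j$ by a smooth function, and subtract from the $i$th approximant its projection to $\mathcal Z_s$. After rescaling, we may thus assume that all the $f_j$ are smooth and 1-bounded.

Apply Proposition 7 to the constant families $\phi_j(n)=f_j(T^nx_0)$. By (9), and by splitting $\mathbb Z^D$ into classes modulo $q$, it suffices to show that
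$$\mathbb M_n\phi_i(b+qn)\overline{\chi(n)}=0$$
for every integer $b$ and every nilsequence $\chi$ of degree at most $s$.

If $s=0$, then $\chi$ is constant and $T^q$ is uniquely ergodic. The mean is a multiple of $\int f_i\,d\mu=0$.

If $s\ge1$, extend $\chi$ to rational arguments by its defining formula. The mean equals
$$\sum_{k=0}^{q-1}\mathbb M_n\,\phi_i(n)\,e\Big(\frac{k(n-b)}q\Big)\overline{\chi\Big(\frac{n-b}q\Big)} .$$
Each term is a correlation of $\phi_i$ with a nilsequence of degree at most $s$. Since $\|\phi_i\|_{U^{s+1}}=0$ by (9), each term vanishes by (F3). ∎

**Proposition 9.** If a pattern has all $\mathcal T_j$ finite, then $\mathcal T_i\le\mathcal S_i$.

*Proof.* Suppose that $s=\mathcal S_i<\mathcal T_i$, and put $k=\max_j\mathcal T_j$. There are $\varepsilon>0$, an infinite set of primes $N$, and 1-bounded functions $f_{j,N}$ such that
$$\|f_{i,N}\|_{U^{s+1}}\to0,\qquad|\Lambda_N(f_{0,N},\dots,f_{t,N})|\ge\varepsilon.$$
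Take $\mathcal U$ on this set of primes. For uniformly bounded sequences of functions on $\mathbb Z/N\mathbb Z$, define norms, inner products and $\Lambda$ as limits along $\mathcal U$.

Let $\mathcal N$ be the vector space of families $(\phi_N)$ in which $\phi_N$ is $N$-periodic. For each $j$, choose $\phi_j^{(m)}\in\mathcal N$ with
$$\|f_j-\phi_j^{(m)}\|_2\to\operatorname{dist}(f_j,\mathcal N)\qquad\text{as }m\to\infty.$$
Projecting their values to the unit disc does not increase these distances, so we may take them 1-bounded. By the parallelogram law, $(\phi_j^{(m)})_m$ is Cauchy for $\|\cdot\|_2$.

We also have $\|f_j-\phi_j^{(m)}\|_{U^{k+1}}\to0$. Otherwise (F4) would give a constant $c>0$ and, for infinitely many $m$, a 1-bounded element of $\mathcal N$ whose correlation with $f_j-\phi_j^{(m)}$ is at least $c$. Adding a suitable multiple of it to $\phi_j^{(m)}$ would lower the squared distance by at least $c^2$. This is impossible for large $m$.

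By the choice of $k$, multilinearity, and the monotonicity of the Gowers norms, it follows that
$$\Lambda(\phi_0^{(m)},\dots,\phi_t^{(m)})\to\Lambda(f_0,\dots,f_t),\qquad\|\phi_i^{(m)}\|_{U^{s+1}}\to0 .$$

Fix $m$. Apply Proposition 7 to the $\phi_j^{(m)}$ with $\mathbf a=0$, obtaining $q$ and $\chi$. For most $N$, multiplication by $q$ is an automorphism of $\mathbb Z/N\mathbb Z$. So for every $m'$,
$$|\Lambda(\phi_0^{(m)},\dots,\phi_t^{(m)})|^2\le\|\phi_i^{(m)}-\phi_i^{(m')}\|_2+\Big|\lim_{\mathcal U}\mathbb M_n\phi^{(m')}_{i,N}(qn)\overline{\chi_N(n)}\Big| .$$
The family $\chi$ does not depend on $m'$, and automorphisms preserve Gowers norms. By (F3), the last term tends to $0$ as $m'\to\infty$. Now let $m\to\infty$ and use the Cauchy property. We obtain $\Lambda(f_0,\dots,f_t)=0$, a contradiction. ∎

## 7. Lower bounds

In this section we fix an $r$-relation with $\deg Q_i=s\ge1$. Write $Q_j=\sum_{\mathbf k}c_{j,\mathbf k}u^{\mathbf k}$ and $d=\max_j\deg Q_j$. The equations defining relations are linear with rational coefficients, so we may assume that $c_{j,\mathbf k}\in\mathbb Z$.

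**Proposition 10.** $\mathcal T_i\ge s$.

*Proof.* Let $\theta(v)\in(-\frac12,\frac12]$ be the signed fractional part of $v$. Choose $\alpha\in(\mathbb Z/N\mathbb Z)^r$ and $\beta\in[0,1]$ uniformly and independently. Define
$$\widetilde Q_j(n)=\sum_{\mathbf k}c_{j,\mathbf k}\prod_{l=1}^rN\theta\Big(\frac{\alpha_ln^{k_l}}N\Big)\in\mathbb Z,\qquad f_j(n)=e\big(\beta\widetilde Q_j(n)\big).$$

*The count is large.* Averaging over $\beta$ gives
$$\mathbb E_{\alpha,\beta}\Lambda_N(f_0,\dots,f_t)=\mathbb P_{\alpha,\mathbf n}\Big(\sum_j\widetilde Q_j(\psi_j(\mathbf n))=0\Big).$$
Let $M$ be the additive group generated by the polynomials $\psi_j^k$, $0\le k\le d$. Let $m_1,\dots,m_B$ be a $\mathbb Z$-basis of $M$. Relation (2) says that
$$\sum_{j,\mathbf k}c_{j,\mathbf k}\,\psi_j^{k_1}\otimes\dots\otimes\psi_j^{k_r}=0\quad\text{in }M^{\otimes r}. \tag{11}$$

Given $\alpha$ and $\mathbf n$, define homomorphisms $\ell_l:M\to\mathbb R$ by $\ell_l(m_b)=\theta(\alpha_lm_b(\mathbf n)/N)$. Let $C$ be a large integer, independent of $N$, and suppose that $|\ell_l(m_b)|\le1/C$ for all $l,b$. Then
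$$\ell_l(\psi_j^k)=\theta\big(\alpha_l\psi_j(\mathbf n)^k/N\big)\qquad(0\le k\le d),$$
because the two sides are congruent modulo 1 and the left side has modulus less than $\frac12$. Applying $\ell_1\otimes\dots\otimes\ell_r$ to (11) gives $\sum_j\widetilde Q_j(\psi_j(\mathbf n))=0$.

For each $\mathbf n$, the pigeonhole principle shows that this smallness condition holds for a proportion at least $C^{-Br}$ of all $\alpha$. Hence $\mathbb E_{\alpha,\beta}\Lambda_N\ge C^{-Br}$.

*The Gowers norm is small.* In the same way,
$$\mathbb E_{\alpha,\beta}\|f_i\|_{U^s}^{2^s}=\mathbb P_{\alpha,x,\mathbf h}\Big(\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}\widetilde Q_i(x+\omega\cdot\mathbf h)=0\Big). \tag{12}$$
For each monomial $\pi(x,\mathbf h)$ of degree at most $d$, including $1$, put $\xi_{l,\pi}=\theta(\alpha_l\pi(x,\mathbf h)/N)$. The vector $\xi$ equidistributes in a unit cube as $N\to\infty$. Indeed, averaging over $\alpha$ bounds any fixed nontrivial Fourier coefficient by the probability that a fixed nonzero polynomial in $(x,\mathbf h)$ vanishes modulo $N$. That probability is $O(1/N)$.

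Each $\theta(\alpha_l(x+\omega\cdot\mathbf h)^k/N)$ is a fixed linear form in $(\xi_{l,\pi})_\pi$ minus a bounded integer. So the sum in (12) equals $N^r\Phi(\xi)$, where $\Phi$ belongs to a finite list of polynomials independent of $N$. These polynomials all have the same part of degree $r$. Its coefficient of $\prod_l\xi_{l,\pi_l}$ is the coefficient of $\prod_l\pi_l(x_l,\mathbf h_l)$ in
$$\sum_\omega(-1)^{|\omega|}Q_i(x_1+\omega\cdot\mathbf h_1,\dots,x_r+\omega\cdot\mathbf h_r).$$
This expression is nonzero: up to sign, it is the general $s$-fold difference of a polynomial of degree $s$.

Thus the event in (12) forces $\xi$ into a fixed closed set of measure zero, and its probability tends to $0$. Since $|\Lambda_N|\le1$, Markov's inequality gives choices of $\alpha,\beta$ with $|\Lambda_N|\ge C^{-Br}/2$ and $\|f_i\|_{U^s}\to0$. So neither $U^s$ nor any lower Gowers norm controls the pattern at $i$. ∎

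**Proposition 11.** If $\Psi$ is a progression, then $\mathcal{HK}_i\ge s$.

*Proof.* Fix a monomial $u_1^{k_1}\cdots u_r^{k_r}$ of degree $s$ in $Q_i$. Setting a variable to zero preserves relations, because $\Psi(0)=0$. So we may assume that every $k_l\ge1$. Next, for $l=1,\dots,r$ in turn, replace each $Q_j$ by $Q_j-Q_j|_{u_l=0}$. Every $Q_j$ is now divisible by $u_1\cdots u_r$, and $Q_i$ still contains the chosen monomial.

**The nilmanifold.** Take the free associative algebra on symbols $a_{l,k}$, for $1\le l\le r$ and $1\le k\le d$, modulo words of length greater than $r$. Let $\mathfrak g$ be the Lie algebra generated by these symbols. Let $\Gamma$ be a lattice in $G=\exp\mathfrak g$ for which they are rational. Put $p_l(u)=\sum_ka_{l,k}u^k$, and use the notation of Lemma 6.

Let $\ell_j$ be the linear functional that sends each word $a_{1,m_1}\cdots a_{r,m_r}$ to $c_{j,\mathbf m}$ and all other words to $0$. The sum
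$$\sum_j\ell_j\big(p_{l_1}(\psi_j(\mathbf n_1))\cdots p_{l_b}(\psi_j(\mathbf n_b))\big)$$
vanishes trivially unless $(l_1,\dots,l_b)=(1,\dots,r)$. In that case it vanishes by (2). Brackets are linear combinations of such products, so $(\ell_0,\dots,\ell_t)$ annihilates $\mathfrak h_\Psi$.

On the other hand, the element
$$\zeta=[\dots[a_{1,k_1},a_{2,k_2}],\dots,a_{r,k_r}]\in\mathfrak g_s$$
satisfies $\ell_i(\zeta)=c_{i,\mathbf k}\ne0$. So the copy of $\zeta$ in the $i$th coordinate does not lie in $\mathfrak h_\Psi$.

**The functions.** Let $\nu$ be the Haar measure associated with $\mathfrak h_\Psi$. Its support is a closed submanifold whose tangent space at the base point is $\mathfrak h_\Psi$. Hence some $\gamma=\exp(\tau\zeta)$, acting on the $i$th coordinate, does not preserve $\nu$. Tensor products of smooth functions separate measures. So there are smooth functions $F_0,\dots,F_t$ on $G/\Gamma$, with $F_i$ of the form $F-F(\gamma\,\cdot)$, such that $\int\bigotimes_jF_j\,d\nu\ne0$.

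Choose algebraically independent reals $\alpha_1,\dots,\alpha_r$, and put
$$g(n)=\exp\Big(\sum_l\alpha_lp_l(n)\Big),\qquad\phi_j(n)=F_j(g(n)\Gamma).$$
Lemma 5, applied to constant sequences $\alpha_l$, gives
$$\mathbb M_{\mathbf n}\prod_j\phi_j(\psi_j(\mathbf n))\ne0. \tag{13}$$

The cube pattern $(x+\omega\cdot\mathbf h)_{\omega\in\{0,1\}^s}$ has stable complexity at most $s-1$ at $\omega=0$. To see this, write a relation as $\sum_\omega R_\omega(\mathbf x+\sum_b\omega_b\mathbf h_b)=0$, with vector variables. For arbitrary vectors $\mathbf v_b$, apply $\prod_{b=1}^s\mathbf v_b\cdot(\nabla_{\mathbf x}-\nabla_{\mathbf h_b})$. This kills every term with $\omega\ne0$ and leaves $\partial_{\mathbf v_1}\cdots\partial_{\mathbf v_s}R_0=0$.

By Lemmas 5 and 6, the limiting distribution of $g$ along cubes is therefore invariant under $\gamma\in\exp\mathfrak g_s$ acting at the vertex $0$. Since $F_i=F-F(\gamma\,\cdot)$, we obtain
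$$\|\phi_i\|_{U^s}=0. \tag{14}$$

**The system.** Let $T$ be the shift on $(G/\Gamma)^{\mathbb Z}$, and let $X$ be the orbit closure of $x_0=(g(n)\Gamma)_{n\in\mathbb Z}$. We show that every power $T^q$, $q\ge1$, is uniquely ergodic on $X$.

Let $W\subset\mathbb Z$ be finite. By BCH,
$$\big(\log(g(w)^{-1}g(w+n))\big)_{w\in W}=\sum_{\mathbf m\ne0}\alpha^{\mathbf m}\,\widetilde p_{\mathbf m}(n),$$
where the sum is finite and the $\widetilde p_{\mathbf m}$ are rational polynomials vanishing at $0$. The nonconstant monomials $\alpha^{\mathbf m}$ are generic.

Let $f$ be a continuous function depending only on the coordinates in $W$. By Lemma 5, $\mathbb M_nf(T^{b+qn}x_0)$ is independent of $b$ and $q$. By (F1), the averages $\mathbb E_{n\in[L]}f\circ T^{qn}$ converge to this constant uniformly on the orbit of $x_0$, and hence uniformly on $X$. Such functions $f$ are dense in $C(X)$, so $T^q$ is uniquely ergodic. In particular, $X$ with its invariant measure is totally ergodic.

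Let $f_j$ be $F_j$ evaluated at the zeroth coordinate. By (9), (13) and (14), we have $\mathcal L(f_0,\dots,f_t)\ne0$ while $\mathbb E(f_i|\mathcal Z_{s-1})=0$. ∎

## 8. Proofs of the theorems

**Theorem B.** Propositions 8 and 11 give $\mathcal{HK}_i=\mathcal S_i$. Propositions 9 and 10 give $\mathcal T_i=\mathcal S_i$. For progressions with $y\in\mathbb Z$, the $\mathcal T_j$ are finite by [P19, Proposition 2.2], after rescaling $y$ to clear denominators. ∎

**Theorem A.** The bound on $\mathcal S_i$ is Proposition 2, and part (2) follows from Theorem B. For part (1), the $L^2$ limit exists by (F5). By Proposition 8 with $s=t-1\ge1$, its integral against every bounded $f_0$ vanishes. So the limit is zero. ∎

**Theorem C.** Combine Propositions 3 and 4 with Theorem B and Kuca's equality $\mathcal W_i=\mathcal A_i$ [K23]. ∎
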